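\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tD}{\widetilde\nabla}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\title[Supercritical parabolic obstacle problems]{Supercritical nonlocal parabolic obstacle problems: optimal and higher regularity of the free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the obstacle problem for $\partial_t+L$, where $L$ is an integro-differential operator of order $2s<1$. Its free boundary was known to be a $C^{1,\alpha}$ graph. We show that it is $C^{1,1}$, singular points included, and that this cannot be improved to $C^2$. Near regular points its time slices are $C^\infty$, and it is $C^\infty$ in space-time whenever the entire slice is regular. Singular points are felt instantly at any distance: between $C^2$ and $C^3$, we determine the exact H\"older exponent at a regular point from the volume swept by the whole free boundary. The main tools are weighted Schauder type estimates and a higher-order boundary Harnack principle in expanding domains.
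\end{abstract}

\maketitle

\section{Introduction}

\subsection{Supercritical parabolic obstacle problems}
For $s\in(0,1/2)$ and $n\ge1$, let
$$
Lv(x)=\int_{\R^n}\bigl(v(x)-v(x+\xi)\bigr)K(\xi)\,d\xi,\qquad P=\partial_t+L,
$$
where, for some $\lambda>0$ and all $j\ge0$,
\begin{equation}\label{eq:K}
K(\xi)\ge\lambda|\xi|^{-n-2s},\qquad |D^jK(\xi)|\le\Lambda_j|\xi|^{-n-2s-j}.
\end{equation}
The model is $L=(-\Delta)^s$, but $K$ need not be even or homogeneous. We study the problem
\begin{equation}\label{eq:pde}
\begin{cases}
\min\{Pw-f,\,w\}=0&\text{in }(0,\infty)\times\R^n,\\
w=0&\text{on }\{0\}\times\R^n.
\end{cases}
\end{equation}
Here $f=f(x)$ is smooth and bounded, and with $\jx=(1+|x|^2)^{1/2}$,
\begin{equation}\label{eq:f}
\begin{gathered}
\sup f>0,\qquad |D^jf|\le C_j\jx^{-n-2s}\quad(j\ge1),\\
\text{outside some ball, either $f>0$ or $f\le-c<0$.}
\end{gathered}
\end{equation}

The main example is $f=-L\varphi$ with $0\le\varphi\in C_c^\infty(\R^n)$, $\varphi\not\equiv0$. Then $w+\varphi$ solves the obstacle problem with obstacle and initial datum $\varphi$, which arises in the pricing of American options under pure jump processes; see \cite{CF}. In addition, the function
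$$
m:=f-Lw
$$
solves the one-phase fractional Stefan problem $\partial_tm+L(m_+)=0$ with initial enthalpy $f$, studied in \cite{DEV}. The alternative $f\le-c$ in \eqref{eq:f} covers the melting of unbounded ice.

The solution is nondecreasing in time. We set
$$
\Gamma(x):=\sup\{t\ge0:w(t,x)=0\},\qquad \Omega:=\{w>0\}=\{t>\Gamma(x)\}.
$$
For positive times, the free boundary is the graph of $\Gamma$ over $G:=\{0<\Gamma<\infty\}$. The function $\Gamma$ is $C^1$ in $G$. Following \cite{RT}, a point $x_0\in G$ is called \emph{regular} if $\nabla\Gamma(x_0)\ne0$, and \emph{singular} otherwise.

The regularity of solutions was first studied by Caffarelli and Figalli \cite{CF}. For $s>1/2$, the regular part of the free boundary is $C^{1,\alpha}$ by Barrios, Figalli, and Ros-Oton \cite{BFR}, and $C^{2,\alpha}$ by Kukuljan \cite{Kuk}. For $s=1/2$, it is $C^{1,\alpha}$ by Figalli, Ros-Oton, and Serra \cite{FRS}. In the supercritical range $s<1/2$, the time derivative dominates the diffusion and those methods do not apply. There, Ros-Oton and Torres-Latorre \cite{RT} proved that $w\in C^{1,1}$ and that $\Gamma\in C^{1,\alpha}$ for some $\alpha>0$. We know of no result beyond $C^{1,\alpha}$ in this range, even at regular points.

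Our objective is to find the optimal regularity of $\Gamma$ and to decide when it is smooth.

\subsection{Boundary Harnack principle}
De Silva and Savin \cite{DS} observed that the quotient of two harmonic functions vanishing on a boundary is smoother than the normal vector. Applied to derivatives of a solution of the obstacle problem, this yields the smoothness of the free boundary. The idea was carried over to stationary nonlocal problems in \cite{JN,AR}; see also \cite{BRW}.

Terracini, Tortone, and Vita \cite{TTV} derived such principles from Schauder estimates for a degenerate equation satisfied by the quotient. Dong and Jeon \cite{DJ} developed this approach for parabolic equations with the weight $x_n^\alpha$, motivated in part by the fractional Laplacian and by finance. Their paper is our starting point. Its estimates do not cover $\partial_t+(-\Delta)^s$, since the extension of \cite{CS} places the time derivative in the boundary condition.

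We keep their general plan: weighted Schauder type estimates come first, and the boundary Harnack principle follows from them. Two difficulties are new.

First, at distance $z$ from the boundary, the equation regularizes only on the much smaller scale $z^{1/(2s)}$. Flattening the boundary by a vertical shift creates a transport term whose commutators are too singular at that scale. We instead use $\Gamma$ itself as a space coordinate, a partial hodograph transform in the spirit of \cite{KN}. This change of variables is independent of time and creates no transport term.

Second, nonlocal parabolic equations do not smooth out the time dependence of distant data \cite{CD}. This is what limits the method of \cite{Kuk}. We estimate only tangential differences, as in the theory of conormal regularity, and keep track of the time regularity of the tails separately.

\subsection{Main results}
Conditions \eqref{eq:K} and \eqref{eq:f} are assumed throughout. The notation is collected in Section~\ref{sub:not}.

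\begin{theorem}\label{thm:C11}
We have $\Gamma\in C^{1,1}_{\rm loc}(G)$.
\end{theorem}

The proof uses only the two-sided bound on $K$ and the conditions $f\in C^{1,1}$, $\sup f>0$, $|\nabla f|\lesssim\jx^{-n-2s}$. It therefore also applies to the rough kernels and $C^{2,1}_c$ obstacles of \cite{RT}.

Near a regular point $x_0$, we may rotate coordinates so that $\partial_n\Gamma(x_0)>0$. Then $\Omega$ is locally $\{x_n<g(x',t)\}$, where $g\in C^{1,1}$ and $\partial_tg>0$.

\begin{theorem}\label{thm:smooth}
Let $x_0$ be a regular point and $t_0=\Gamma(x_0)$.
\begin{enumerate}
\item[(i)] For every $k$, the derivatives $D_{x'}^kg$ and $D_{x'}^k\partial_tg$ are locally bounded. In particular, the time slices of the free boundary are $C^\infty$ near regular points.
\item[(ii)] If all points of $\{\Gamma=t_0\}$ are regular, then $\Gamma$ is $C^\infty$ in a neighborhood of this set.
\end{enumerate}
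\end{theorem}

The global hypothesis in (ii) cannot be dropped. For $t_0>0$, let $\tau(t_0)$ be the supremum of all $\tau\in[0,1]$ such that, for some $C$ and $\delta>0$,
\begin{equation}\label{eq:vol}
|\{t<\Gamma\le t'\}|\le C(t'-t)^\tau\qquad\text{whenever }t_0-\delta<t<t'<t_0+\delta.
\end{equation}
The left-hand side is the volume swept by the whole free boundary between the times $t$ and $t'$.

\begin{theorem}\label{thm:exact}
Let $x_0$ be a regular point and $t_0=\Gamma(x_0)$. Then $\Gamma$ is $C^{2,\tau}$ near $x_0$ for every $\tau\in(0,\tau(t_0))$, and for no $\tau\in(\tau(t_0),1)$. If $|\{\Gamma=t_0\}|>0$, then $\Gamma$ is not $C^2$ in any neighborhood of $x_0$.
\end{theorem}

Thus, up to order three, all regular points of a slice have the same H\"older exponent.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] Theorem~\ref{thm:C11} is optimal. Regular points exist whenever $\inf f<0$. For any regular point $x_0$, one can add to $f$ a $C_c^\infty$ function vanishing near $x_0$ so that $x_0$ stays regular, but $\Gamma$ is not $C^2$ near $x_0$.
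\item[(ii)] If $\Gamma$ is $C^3$ near a single regular point of $\{\Gamma=t_0\}$, then the singular points of this slice form a set which is empty or has upper Minkowski dimension at most $n-2$.
\item[(iii)] Let $n=1$. Either $\Gamma$ is $C^\infty$ near every point of $\{\Gamma=t_0\}$ and all these points are regular, or $\Gamma$ is not $C^{2,\tau}$ for any $\tau>1/2$ near any regular point of this slice.
\end{enumerate}
\end{corollary}

\begin{remark}
For $n\le2$, Sard's theorem holds for $C^{1,1}$ functions \cite{Bat}, so Theorem~\ref{thm:smooth}(ii) applies at almost every time. We do not estimate the set of singular times in higher dimensions. Nor do we determine the exponent on singular slices with $\tau(t_0)=1$.
\end{remark}

Our last result is the boundary Harnack principle. Let $\Omega$ now be any open set which coincides near the origin with $\{x_n<g(x',t)\}$, where
\begin{equation}\label{eq:g}
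g\in C^{1,1},\qquad g(0)=0,\qquad\partial_tg(0)>0.
\end{equation}
We call $v$ a \emph{solution} if it is bounded and Lipschitz in $I\times\R^n$ for an open interval $I\ni0$, and if near the origin $v=0$ outside $\Omega$ and $Pv=F$ in $\Omega$ for some smooth $F$. We set
$$
\ep_\beta:=\frac{1-2s}{8(n+2\beta+4)}.
$$

\begin{theorem}\label{thm:BHP}
Let $u$ and $v$ be solutions with $u\ge c\operatorname{dist}(\cdot,\partial\Omega)$ in $\Omega$ near the origin, for some $c>0$. Then $v/u$ has a continuous trace $q(x',t)$ on $\partial\Omega$ near the origin. For $\beta\ge1$ and $0<\ep\le\ep_\beta$, the following hold near the origin.
\begin{enumerate}
\item[(i)] If $\nabla_{x',t}\,g$ is $\cC^\beta$ in $x'$ uniformly in $t$, then $q$ is $\cC^{\beta+\ep}$ in $x'$ uniformly in $t$.
\item[(ii)] If $\nabla_{x',t}\,g\in\cC^\beta$ and $u,v$ are weakly $\cC^{\beta+\ep}$ at $t=0$, then $q\in\cC^{\beta+\ep}$.
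\end{enumerate}
\end{theorem}

\subsection{Notation and structure of the paper}\label{sub:not}
We write $x=(x',x_n)$, $a_+=\max\{a,0\}$, and $\nabla=\nabla_x$. The relation $a\lesssim b$ means $a\le Cb$, with $C$ independent of the points and increments involved.

For an integer $k\ge0$ and $0<\alpha\le1$, we put $\cC^{k+\alpha}:=C^{k,\alpha}$. In particular, $\cC^1$ is the Lipschitz class. Let $\Delta_h\phi=\phi(\cdot+h)-\phi$. We use the following standard facts, and their local versions (see \cite{Tri}):
\begin{gather}
\|\Delta_h^j\phi\|_\infty\lesssim|h|^{\min\{j,\sigma\}}\|\phi\|_{\cC^\sigma}\qquad(j\ge0,\ |h|\le1),\label{eq:D1}\\
\phi\in L^\infty,\ \ \|\Delta_h^N\phi\|_\infty\lesssim|h|^\sigma\ \text{for small }h\ \Longrightarrow\ \phi\in\cC^{\sigma'}\ \ (\sigma'<\sigma\le N).\label{eq:D2}
\end{gather}
The class $\cC^\sigma$ is stable under products, under composition with smooth outer functions, and under composition with $\cC^{\max\{1,\sigma\}}$ inner maps.

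A \emph{test function} is a function $\phi\in C^\infty(\R^n)$ for which all the norms
$$
\|\phi\|_{(k)}:=\sum_{j\le k}\sup_x\jx^{n+2s}|D^j\phi(x)|
$$
are finite. If $L^*$ denotes the operator with kernel $K(-\xi)$, then $\|L^*\phi\|_{(k)}\lesssim\|\phi\|_{(k+1)}$. A bounded function $v(t,x)$ is \emph{weakly $\cC^\beta$ at $t_0$} if, for some $k$ and some open interval $I\ni t_0$,
$$
\Bigl\|\int v(\cdot,x)\phi(x)\,dx\Bigr\|_{\cC^\beta(I)}\lesssim\|\phi\|_{(k)}\qquad\text{for all test functions }\phi.
$$

Section~\ref{sec:pre} contains preliminary lemmas, and Theorem~\ref{thm:C11} is proved in Section~\ref{sec:C11}. We derive the Schauder type estimates in Section~\ref{sec:Sch} and Theorem~\ref{thm:BHP} in Section~\ref{sec:BHP}. The remaining results are proved in Section~\ref{sec:HO}.

\section{Preliminary lemmas}\label{sec:pre}

Since $2s<1$, the function $Lv$ is bounded and continuous whenever $v$ is bounded and $C^\theta$ for some $\theta>2s$. Accordingly, equations will be understood pointwise.

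\begin{lemma}\label{lem:MP}
Let $\zeta$ be bounded and continuous in $[t_1,t_2]\times\R^n$ and Lipschitz in $x$, with $\zeta(t_1,\cdot)\ge0$. Suppose that at each point where $\zeta<0$, the derivative $\partial_t\zeta$ exists and, for some $a\in[0,1]$ depending on the point,
$$
\partial_t\zeta+aL\zeta\ge-a\int\zeta_+(t,x+\xi)K(\xi)\,d\xi.
$$
Then $\zeta\ge0$.
\end{lemma}

\begin{proof}
Put $\zeta_0=\min\{\zeta,0\}$. Where $\zeta<0$, the hypothesis reads $\partial_t\zeta_0+aL\zeta_0\ge0$. Take $C_0>\|L\jx^s\|_\infty$. If $\zeta$ is negative somewhere, then for small $\ep>0$ the function $\zeta_0+\ep(\jx^s+C_0(t-t_1))$ has a negative minimum. At the minimum point, $t>t_1$, $\zeta<0$, $\partial_t\zeta_0\le-\ep C_0$, and $L\zeta_0<\ep C_0$. This is a contradiction.
\end{proof}

For even kernels and $f=-L\varphi$ with $\varphi$ compactly supported, the next lemma is essentially contained in \cite{RT}. We include a proof, by similar barrier arguments, because our class of data is larger.

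\begin{lemma}\label{lem:basic}
There is a unique function $w$, bounded and Lipschitz on bounded time intervals, with $\partial_tw=(f-Lw)_+$ and $w(0,\cdot)=0$. It solves \eqref{eq:pde}. For every $T>0$, the following hold in $[0,T]\times\R^n$.
\begin{enumerate}
\item[(i)] $w\in C^{1,1}$, $m\in C^1$, $\min\{\Gamma,T\}$ is Lipschitz, and $\{0<\Gamma\le T\}$ is bounded.
\item[(ii)] Each first-order derivative $v=\partial w$ vanishes where $0<t\le\Gamma(x)$. Moreover, $\partial m=\partial f-Lv$ everywhere, and $Pv=\partial f$ in $\Omega$.
\item[(iii)] $\partial_tm\gtrsim\jx^{-n-2s}$ where $0<t\le\Gamma(x)$. Moreover, $\Gamma\in C^1(G)$ and
\begin{equation}\label{eq:grad}
\nabla\Gamma(x)=-\frac{\nabla m}{\partial_tm}(\Gamma(x),x).
\end{equation}
\item[(iv)] There are $z_0>0$ and a Lipschitz function $Z$ with values in $[0,z_0]$ such that $Z=0$ where $0<t\le\Gamma(x)$, $Z>0$ in $\Omega$, and $PZ\ge1/2$ where $0<Z<z_0$.
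\end{enumerate}
\end{lemma}

\begin{proof}
Constants may depend on $T$, which we enlarge when necessary. We repeatedly write $p_+-q_+=a(p-q)$ with $a\in[0,1]$ in order to apply Lemma~\ref{lem:MP} to differences of solutions.

\step1 Replace $K$ by $K\mathbf 1_{|\xi|>\delta}$. The equation becomes a globally Lipschitz ordinary differential equation in $C_b(\R^n)$, and Lemma~\ref{lem:MP} holds without the Lipschitz assumption. Comparison with constants and with translates gives $0\le w\le t\|f\|_\infty$ and $|\nabla w|\le t\|\nabla f\|_\infty$. Hence $|Lw|\lesssim t$, uniformly in $\delta$. Letting $\delta\to0$ along a subsequence, we obtain a solution with
\begin{equation}\label{eq:init}
\partial_tw=m_+,\qquad |m-f|+|\nabla w|\lesssim t.
\end{equation}
Uniqueness follows from Lemma~\ref{lem:MP}.

On any time interval where $m(\cdot,x)<0$, the function $w(\cdot,x)$ is constant. Since $w$ is nondecreasing in time at all other points, $m(\cdot,x)$ is nondecreasing on this interval. Thus $m(t,x)<0$ implies $m(\cdot,x)<0$ on $[0,t]$, and so $w(t,x)=0$. Consequently $Pw\ge f$, with equality in $\Omega$.

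If $f>0$ outside a ball, then $\Gamma=0$ there. If $f\le-c$ outside a ball, take $0\le\eta\in C_c^\infty$ with $\eta=1$ in $B_1$. For large $R$, the function $\bar w=(\|f\|_\infty+c)\,t\,\eta(x/R)$ satisfies $|L\bar w|\le c$ for $t\le T+1$, hence $\partial_t\bar w\ge(f-L\bar w)_+$. Therefore $w\le\bar w$. In both cases $\{0<\Gamma\le T\}$ is bounded.

\step2 Let $\phi=c(r^2-|x-\bar x|^2)_+$ be a small bump with $f\ge2\sup\phi$ on $\supp\phi$. Since $L\phi$ is continuous and is negative on $\{\phi=0\}$, we have $L\phi\le C\phi$. The quotient
$$
w^h(t,x):=\bigl(w(t+h,x)-w(t,x)\bigr)/h
$$
satisfies $\partial_tw^h+aLw^h=0$, and $w^h(0,\cdot)\ge\phi$ for small $h>0$ by \eqref{eq:init}. Lemma~\ref{lem:MP} gives $w^h\ge e^{-Ct}\phi$. Hence
\begin{equation}\label{eq:mass}
\partial_tw\ge c>0\quad\text{in }[0,T]\times B\quad\text{for some ball }B.
\end{equation}

For small $h\in\R^n$, let $\zeta=w(t+A|h|,x)-w(t,x+h)$. Then
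$$
\partial_t\zeta+aL\zeta=a\bigl(f(x)-f(x+h)\bigr).
$$
If $A$ is large, \eqref{eq:mass} gives $\zeta\ge cA|h|/2$ in $B$. By \eqref{eq:K} and \eqref{eq:f}, for $A$ larger still,
$$
\int\zeta_+(t,x+\xi)K(\xi)\,d\xi\ge c'A|h|\jx^{-n-2s}\ge|f(x)-f(x+h)|.
$$
So $\zeta\ge0$ by Lemma~\ref{lem:MP}. It follows that $\min\{\Gamma,T\}$ is Lipschitz and $|\nabla w|\le A\,\partial_tw$.

\step3 Put $z=(t-\min\{\Gamma,T+2\}+f_+)_+$ and $Z=\min\{z,z_0\}$. Since $\Gamma=0$ where $f>0$, the function $z$ vanishes at positive times exactly outside $\Omega$. As $z$ is Lipschitz, $|LZ|\lesssim z_0^{1-2s}$. This proves (iv) for small $z_0$.

We compare $w^h$ with $C_1(Z(t+h,x)+h)$. If $C_1$ is large, the latter dominates $w^h$ at $t=0$ by \eqref{eq:init}, and also wherever $Z(t+h,x)\in\{0,z_0\}$. At the remaining points $(t+h,x)\in\Omega$, so $Pw^h\le0$. Lemma~\ref{lem:MP} and Step 2 yield
\begin{equation}\label{eq:lin}
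\partial_tw+|\nabla w|\lesssim z.
\end{equation}

\step4 Let $\zeta=\Delta_h\Delta_kw$, where $h,k\in\R^{n+1}$ are small and have nonnegative time components, $k$ is parallel to a coordinate axis, and $|k|\le|h|$. We have $|\zeta|\lesssim|h||k|$ at $t=0$ by \eqref{eq:init}. By \eqref{eq:lin}, the same bound holds for $t>0$ if one of the four points involved lies outside $\Omega$. Otherwise $|P\zeta|\lesssim|h||k|$. Comparison with $C(1+t)|h||k|$ gives $w\in C^{1,1}$.

Now $m\in C^1$, and (ii) follows from $\partial_tw=m$ in $\Omega$. Where $0<t\le\Gamma(x)$, we have $\partial_tm=\int\partial_tw(t,x+\xi)K(\xi)\,d\xi$, which is bounded below by \eqref{eq:mass}. Finally, $m(\Gamma(x),x)=0$ for $x\in G$, and the implicit function theorem gives \eqref{eq:grad}.
\end{proof}

We also need the usual interior estimate in the space variables.

\begin{lemma}\label{lem:int}
Let $0<r\le1$, and let $u\in L^\infty((-r^{2s},0)\times\R^n)$ satisfy $Pu=F$ in $(-r^{2s},0)\times B_r$ in the sense of distributions. Then, for every $k$,
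$$
r^k|\nabla^ku|\le C_k\bigl(\|u\|_\infty+\|F\|_{C^{k+1}}\bigr)\quad\text{in }(-r^{2s}/2,0)\times B_{r/2}.
$$
\end{lemma}

\begin{proof}
Since \eqref{eq:K} is scale invariant, we may take $r=1$. As $K-\lambda|\xi|^{-n-2s}\ge0$, the operator $e^{-tL}$ is the composition of $e^{-ct(-\Delta)^s}$ with convolution by a probability measure. It therefore maps $\cC^a$ to $\cC^{a+s}$ with norm $\lesssim t^{-1/2}$ for $t\le1$ and $a\ge0$, where $\cC^0=L^\infty$. For a cutoff $\chi$ vanishing near the parabolic boundary,
$$
P(\chi u)=\chi F+u\,\partial_t\chi+\int\bigl(\chi(t,x)-\chi(t,x+\xi)\bigr)u(t,x+\xi)K(\xi)\,d\xi.
$$
If $u\in L^\infty_t\cC^a_x$ near $\supp\chi$, the right-hand side belongs to $L_t^\infty\cC_x^a$. Indeed, for small $\xi$ the first factor is $O(|\xi|)$, and for the other $\xi$ we differentiate the kernel. Duhamel's formula gives $\chi u\in L_t^\infty\cC_x^{a+s}$, and we iterate.
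\end{proof}

\section{Optimal regularity of the free boundary}\label{sec:C11}

We compare the solution with a translate whose free boundary passes through the same point. No flattening is used, so singular points need no separate treatment.

\begin{proof}[Proof of Theorem~\ref{thm:C11}]
Let $\overline{B_{4\rho}(x_0)}\subset G$ with $\rho\le1$. For small $h\in\R^n$ and $r\le2\rho$, set
$$
\omega(r):=\sup_{B_r(x_0)}|\nabla\Gamma(\cdot+h)-\nabla\Gamma|.
$$
Fix $r,\delta>0$ with $r+\delta\le2\rho$ and $\delta\le\rho$, and a point $x_1\in B_r(x_0)$. Constants below do not depend on $h,r,\delta,x_1$. For a first-order derivative $v=\partial w$, we write
$$
t_1=\Gamma(x_1),\qquad \ell=\Gamma(x_1+h)-t_1,\qquad \zeta(t,x)=v(t+\ell,x+h)-v(t,x).
$$
Since $v$ is Lipschitz, $|\zeta|\lesssim|h|$ in $[t_1/2,t_1]\times\R^n$.

\step1 With $M=\omega(r+\delta)+|h|/\delta$ and $d(x)=\min\{|x-x_1|,1\}$, we claim that
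\begin{equation}\label{eq:claim}
|\zeta(t_1,x)|\lesssim M\,d(x).
\end{equation}
Let $\Gamma^h=\Gamma(\cdot+h)-\ell$ and $\Omega'=\{t>\max\{\Gamma,\Gamma^h\}\}$. In $\Omega'$, we have $|P\zeta|\lesssim|h|$.

Outside $\Omega'$, we have $|\zeta|\lesssim Md$. For $x\notin B_\delta(x_1)$ this follows from $|\zeta|\lesssim|h|$. For $x\in B_\delta(x_1)$, one of the two terms in $\zeta$ vanishes, and the other is bounded by a multiple of
$$
|\Gamma^h(x)-\Gamma(x)|\le\omega(r+\delta)|x-x_1|,
$$
because $\Gamma^h(x_1)=\Gamma(x_1)$. The bound $|\zeta|\lesssim Md$ also holds at $t=t_1/2$, since $\Gamma(x)<t_1/2$ forces $d(x)\gtrsim1$.

Let $Z$ be as in Lemma~\ref{lem:basic}(iv), and set $\Theta=C_1M(d+C_2Z)$. Since $Ld$ is bounded, we can choose $C_2$ and then $C_1$ so that $P\Theta\ge|P\zeta|$ in $\Omega'\cap\{Z<z_0\}$, while $\Theta\ge|\zeta|$ at all other points and at $t=t_1/2$. Lemma~\ref{lem:MP} gives $|\zeta|\le\Theta$. As $Z(t_1,\cdot)$ is bounded, Lipschitz, and zero at $x_1$, \eqref{eq:claim} follows.

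\step2 By Lemma~\ref{lem:basic}(ii), using \eqref{eq:claim} for $|\xi|<\delta$ and $|\zeta|\lesssim|h|$ for $|\xi|\ge\delta$,
\begin{align*}
|\partial m(t_1+\ell,x_1+h)-\partial m(t_1,x_1)|&\lesssim|h|+\int|\zeta(t_1,x_1+\xi)|K(\xi)\,d\xi\\
&\lesssim M\delta^{1-2s}+|h|\delta^{-2s}.
\end{align*}
Since $\partial_tm\gtrsim1$ on this part of the free boundary, \eqref{eq:grad} implies
$$
\omega(r)\le C\delta^{1-2s}\omega(r+\delta)+C|h|\delta^{-2s}.
$$
Choose $\delta_0\le\rho/2$ with $C\delta_0^{1-2s}\le1/4$, and iterate from $r=\rho$ with $\delta=2^{-j}\delta_0$. Since $\omega$ is bounded, we obtain
$$
\omega(\rho)\le C|h|\sum_{j\ge0}4^{-j}(2^{-j}\delta_0)^{-2s}\lesssim|h|.\qedhere
$$
\end{proof}

\section{Schauder type estimates}\label{sec:Sch}

In this section and the next, $\Omega$ and $g$ are as in \eqref{eq:g}. We regard $g$ as a function of $y=(y',y_n)\in\R^n$, where $y_n$ plays the role of time. Let $E$ be one of the spaces
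$$
E_0=\R^{n-1}\times\{0\},\qquad E_1=\R^n.
$$
A function of $y$, or of $(y,z)$, belongs to $\cC_E^\sigma$ if its restrictions to the sets $(y+E)\times\{z\}$ are bounded in $\cC^\sigma$ uniformly in $(y,z)$. Differences $\Delta_h$ are taken in $y$, with $h\in E$ small and $z$ fixed. We assume that
$$
\beta\ge1,\qquad D_yg\in\cC_E^\beta\ \text{ near }0.
$$
A solution $v$ is called \emph{admissible} if either $E=E_0$, or $E=E_1$ and $v$ is weakly $\cC^\beta$ at $t=0$.

By cutting off the difference between $g$ and its linearization at $0$, we extend $g$ from a small ball to $\R^n$ so that $D_yg\in\cC^\beta_E$ and $J:=\partial_{y_n}g\ge c>0$ everywhere. Define the bi-Lipschitz maps
$$
\psi(y)=(y',g(y)),\qquad\Psi(y,z)=(y_n+z,\psi(y)),
$$
and write $V=v\circ\Psi$. Thus $z$ is the time elapsed since the boundary passed through $\psi(y)$, and $\Omega$ corresponds to $\{z>0\}$ near the origin. A displacement in space at fixed time corresponds to $(y,z)\mapsto(y+\xi,z-\xi_n)$. Hence $(Pv)\circ\Psi=\partial_zV+\cL V$, where
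\begin{gather*}
\cL V(y,z)=\int\delta_\xi V(y,z)\,k(y,\xi)\,d\xi,\qquad\delta_\xi V(y,z)=V(y,z)-V(y+\xi,z-\xi_n),\\
k(y,\xi)=K\bigl(\psi(y+\xi)-\psi(y)\bigr)J(y+\xi).
\end{gather*}
The function $y\mapsto(\psi(y+\xi)-\psi(y))/|\xi|$ is bounded in $\cC_E^\beta$ and takes values in a fixed annulus. So, by \eqref{eq:K},
\begin{equation}\label{eq:k}
\|k(\cdot,\xi)\|_{\cC^\beta_E}\lesssim|\xi|^{-n-2s}.
\end{equation}
We also use the operator $\tD=(D_{y'},\partial_{y_n}-\partial_z)$, for which $\tD V=((\nabla v)\circ\Psi)\,D\psi$.

For a cutoff $\chi=\chi(x)$ equal to $1$ near $0$, consider the tail
\begin{equation}\label{eq:tail}
H(t,x)=\int((1-\chi)v)(t,x+\xi)K(\xi)\,d\xi.
\end{equation}
Near the origin, $P(\chi v)=F+H$ in $\Omega$, and all $x$-derivatives of $H$ are bounded. If $v$ is weakly $\cC^{\beta'}$ at $0$, these derivatives are $\cC^{\beta'}$ in $t$, because they are integrals of $v$ against test functions. Since $D\psi\in\cC_E^\beta$, it follows that
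\begin{equation}\label{eq:tailreg}
H\circ\Psi\in\cC_E^{\min\{\beta',\beta+1\}}\ \text{ near }0,
\end{equation}
where for $E=E_0$ we may take $\beta'=\infty$ without any assumption on time regularity.

From now on, we fix
$$
\theta=s+\tfrac12\in(2s,1),\qquad\varrho=z^{1/(2s)}.
$$
Functions multiplied by powers of $z$ are considered in $\{z>0\}$. The aim of this section is the following estimate.

\begin{theorem}\label{thm:Sch}
Let $v$ be an admissible solution. Then, for every $0<\sigma<\beta$, the functions $z^{-\theta}V$ and $z^{1-\theta}\partial_zV$ belong to $\cC_E^\sigma$ near $0$.
\end{theorem}

Fix an integer $N>\beta+1$. Let $\chi=\chi_1(t)\chi_2(x)$ be a cutoff equal to $1$ near the origin, and write $\tilde v=\chi v$ and $\tilde V=\tilde v\circ\Psi$. If $\supp\chi$ is small, then $\tilde V$ is supported in $\{0\le z\le1\}$. Moreover, by \eqref{eq:tailreg},
\begin{equation}\label{eq:loc}
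\partial_z\tilde V+\cL\tilde V=\tilde F\quad\text{in $\{z>0\}$ near $0$},\qquad\tilde F\in\cC_E^\beta.
\end{equation}

\begin{lemma}\label{lem:comm}
Let $0<\sigma<\sigma'\le\beta$, and suppose that $z^{-\theta}V\in\cC_E^{\sigma'}$ near $0$. Then
\begin{equation}\label{eq:der}
\varrho z^{-\theta}\,\tD V,\quad z^{1-\theta}\partial_zV\in\cC_E^\sigma\quad\text{near }0.
\end{equation}
Moreover, if $\supp\chi$ is sufficiently small, then in $\{z>0\}$ near $0$,
\begin{equation}\label{eq:comm}
|(\partial_z+\cL)\Delta_h^N\tilde V|\lesssim|h|^{\min\{\beta,\sigma+1\}}z^{\theta-1}.
\end{equation}
\end{lemma}

\begin{proof}
We take $\supp\chi$ so small that $z^{-\theta}\tilde V\in\cC_E^{\sigma'}$ globally.

\step1 We first estimate $u:=\nabla\tilde v$. A point of height $z\in(0,1]$ near $\supp\chi$ is the top center of a cylinder in $\Omega$ with radius $c\varrho$ and duration $(c\varrho)^{2s}$. Lemma~\ref{lem:int}, applied to the bounded function $\nabla v$, gives
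$$
|\nabla^ju|\le C_j\varrho^{-j}\quad\text{at height }z,\qquad j\ge0.
$$
Fix $0<\ep<\sigma'-\sigma$ and an integer $j$ with $\ep j\ge\beta$. Let $\phi\in C_c^\infty(B_1)$ have integral one and vanishing moments of orders $1,\dots,j$. For $\ell=c\varrho|h|^\ep$, put $\phi_\ell=\ell^{-n}\phi(\cdot/\ell)$ and $u_\ell=u*_x\phi_\ell$. By Taylor's formula, $|u-u_\ell|\lesssim|h|^\beta$ at height $z$. On the other hand,
$$
u_\ell(\Psi(y,z))=\int\tilde V(y+\xi,z-\xi_n)\,(\nabla\phi_\ell)\bigl(\psi(y)-\psi(y+\xi)\bigr)J(y+\xi)\,d\xi.
$$
Only $|\xi|\le C\ell\le z/2$ contributes. For such $\xi$, the function $(\psi(y)-\psi(y+\xi))/\ell$ is bounded in $\cC_E^\beta$. Thus the $\cC_E^{\sigma'}$ norm of the right-hand side, at this fixed $z$, is $\lesssim z^\theta/\ell$. Since $z^\theta/\varrho\ge1$, we obtain
$$
|\Delta_h^N(u\circ\Psi)|\lesssim|h|^{\sigma'-\ep}z^\theta/\varrho.
$$
By \eqref{eq:D2} and $D\psi\in\cC^\beta_E$, it follows that $\varrho z^{-\theta}\tD\tilde V\in\cC_E^\sigma$.

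\step2 Let $W=\Delta_h^i\tilde V$ with $0\le i\le N$, and let $0<z\le1$. We use Step 1 for $|\xi|<\varrho/2$ and the hypothesis for $|\xi|\ge\varrho/2$. By \eqref{eq:D1}, $\varrho^{2s}=z$, and $2s<\theta<1$,
\begin{equation}\label{eq:M}
\begin{split}
\int\frac{|\delta_\xi W(y,z)|}{|\xi|^{n+2s}}\,d\xi
&\lesssim|h|^{\min\{i,\sigma\}}\Bigl(\frac{z^\theta}{\varrho}\varrho^{1-2s}+\int_{|\xi|\ge\varrho/2}\frac{\min\{1,z+|\xi|\}^\theta}{|\xi|^{n+2s}}\,d\xi\Bigr)\\
&\lesssim|h|^{\min\{i,\sigma\}}z^{\theta-1}.
\end{split}
\end{equation}
The discrete Leibniz rule gives
$$
\Delta_h^N(\cL\tilde V)-\cL\Delta_h^N\tilde V=\sum_{j=1}^N\binom Nj\int\Delta_h^jk(y,\xi)\,(\delta_\xi\Delta_h^{N-j}\tilde V)(y+jh,z)\,d\xi.
$$
By \eqref{eq:k} and \eqref{eq:M}, the $j$th term is $\lesssim|h|^{\min\{j,\beta\}+\min\{N-j,\sigma\}}z^{\theta-1}$. For $j\ge1$, the exponent of $|h|$ is at least $\min\{\beta,\sigma+1\}$. Together with \eqref{eq:loc}, this proves \eqref{eq:comm}.

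Finally, \eqref{eq:M} with $i=N$ gives $|\cL\Delta_h^N\tilde V|\lesssim|h|^\sigma z^{\theta-1}$. Hence $|\Delta_h^N\partial_zV|\lesssim|h|^\sigma z^{\theta-1}$ near $0$. Since $\sigma<\sigma'$ is arbitrary, \eqref{eq:D2} yields the second assertion in \eqref{eq:der}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sch}]
Let $\sigma_*$ be the supremum of all $\sigma\in(0,\beta]$ for which $z^{-\theta}V\in\cC_E^\sigma$ near $0$. Since $V$ is Lipschitz and vanishes for $z\le0$, we have $\sigma_*\ge1-\theta$. By Lemma~\ref{lem:comm}, it suffices to show that $\sigma_*=\beta$. Fix $0<\sigma<\sigma_*$ and put $\kappa=(\theta-2s)/2$.

\step1 We first gain regularity at the cost of a worse weight. Since $\partial_{y_n}=\tD_n+\partial_z$ and $\varrho\le z$, \eqref{eq:der} gives $\varrho z^{-\theta}D_yV\in\cC_E^\sigma$ near $0$. Choose $\chi$ with support so small that this bound and $z^{-\theta}\tilde V\in\cC^\sigma_E$ hold globally for $\tilde V$, and that \eqref{eq:comm} holds. Let
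$$
\zeta:=\Delta_h^N\tilde V=\int_0^1\Delta_h^{N-1}(h\cdot D_y\tilde V)(y+\mu h,z)\,d\mu.
$$
Then $|\zeta|\lesssim|h|^\sigma z^\theta$ and $|\zeta|\lesssim|h|^{\sigma+1}z^{\theta-1/(2s)}$. Taking a weighted geometric mean, we get $|\zeta|\lesssim|h|^{\sigma+2s\kappa}z^{\theta-\kappa}$.

Write $\Phi_a=\min\{z_+,1\}^a$. We have shown that, for some $r>0$ and $M=C|h|^{\min\{\beta,\sigma+2s\kappa\}}$,
\begin{gather*}
|\zeta|\le M\Phi_{\theta-\kappa}\quad\text{everywhere},\\
|(\partial_z+\cL)\zeta|\le Mz^{\theta-1}\quad\text{for }|y|<r,\ 0<z<r.
\end{gather*}

\step2 We now restore the weight by a barrier. Let $\eta=\eta(y)$ be smooth, with $0\le\eta\le1$, $\eta=0$ in $B_{r/2}$, and $\eta=1$ outside $B_r$. Set
$$
\Theta=M\bigl(C_1\Phi_\theta+\eta\,\Phi_{\theta-\kappa}\bigr).
$$
Both $\Phi_\theta$ and $\eta\Phi_{\theta-\kappa}$ are bounded and H\"older continuous with exponents larger than $2s$, so $\cL$ maps them to bounded functions. Hence
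$$
(\partial_z+\cL)\Theta\ge M\bigl(C_1(\theta z^{\theta-1}-C)-C\bigr)>Mz^{\theta-1}
$$
in $U=\{|y|<r,\ 0<z<z_1\}$, provided that $z_1<r$ is small and $C_1$ is large. If also $C_1\ge z_1^{-\kappa}$, then $|\zeta|\le\Theta$ outside $U$.

A positive maximum of $\pm\zeta-\Theta$ would therefore be attained in $U$. At such a point $(\partial_z+\cL)(\pm\zeta-\Theta)\ge0$, which is impossible. Thus $|\zeta|\le C_1Mz^\theta$ for $|y|<r/2$.

By \eqref{eq:D2}, $\sigma_*\ge\min\{\beta,\sigma+2s\kappa\}$. Letting $\sigma\uparrow\sigma_*$, we conclude that $\sigma_*=\beta$.
\end{proof}

\section{Boundary Harnack principle}\label{sec:BHP}

We keep the setting of Section~\ref{sec:Sch}. For a solution $v$ and $y$ near $0$, define
$$
S[v](y)=\int v(y_n,\psi(y)+\xi)K(\xi)\,d\xi,\qquad\cN[v](y)=F(\Psi(y,0))+S[v](y).
$$
The function $\partial_tv=F-Lv$ is continuous up to $\partial\Omega$, where $v$ vanishes. Therefore
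\begin{equation}\label{eq:trace}
V(y,z)/z\to\cN[v](y)\quad\text{as }z\downarrow0,\ \text{ locally uniformly in }y.
\end{equation}
The key point is that the local part of $S[v]$ is smoother than the normal vector.

\begin{lemma}\label{lem:gain}
Let $v$ be an admissible solution, and let $0<\sigma<\beta$. For every smooth $\chi=\chi(x)$ supported in a sufficiently small neighborhood of $0$, the following hold.
\begin{enumerate}
\item[(i)] If $E=E_1$, then for an open interval $I\ni0$ and all smooth $\phi$,
$$
\Bigl\|\int\chi v(\cdot,x)\phi(x)\,dx\Bigr\|_{\cC^{1+\sigma}(I)}\lesssim\|\phi\|_{C^{\lceil\beta\rceil}}.
$$
\item[(ii)] If $\chi=1$ near $0$, then $S[\chi v]\in\cC_E^{\beta+\ep_\beta}$ near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The substitution $x=\psi(y',t-z)$ gives
$$
\frac{d}{dt}\int\chi v\phi\,dx=\int_{z>0}\partial_zV(y',t-z,z)\,\bigl[((\chi\phi)\circ\psi)J\bigr](y',t-z)\,dy'\,dz.
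$$
By Theorem~\ref{thm:Sch}, the $\cC^\sigma$ norm in $t$ of the integrand is $\lesssim z^{\theta-1}\|\phi\|_{C^{\lceil\beta\rceil}}$. This is integrable over the bounded region involved.

(ii) We may assume $\sigma>\beta-\ep_\beta$. Let $\eta\in C_c^\infty(B_2)$ equal $1$ in $B_1$. For small $r>0$, we split $S[\chi v]=S_1+S_2$ by inserting the factors $\eta(\xi/r)$ and $1-\eta(\xi/r)$. For $y$ near $0$,
$$
S_1(y)=\int_{|\xi|\le Cr}V(y+\xi,-\xi_n)\,\eta\Bigl(\frac{\psi(y+\xi)-\psi(y)}r\Bigr)k(y,\xi)\,d\xi.
$$
The middle factor is bounded in $\cC_E^\beta$. Hence Theorem~\ref{thm:Sch} and \eqref{eq:k} give
$$
\|S_1\|_{\cC_E^\sigma}\lesssim\int_{|\xi|\le Cr}|\xi|^{\theta-n-2s}\,d\xi\lesssim r^{\theta-2s}.
$$

Next, $S_2(y)=H_r(y_n,\psi(y))$, where
$$
H_r(t,x)=\int\chi v(t,\bar x)K_r(\bar x-x)\,d\bar x,\qquad K_r=(1-\eta(\cdot/r))K,
$$
and $|D^jK_r|\lesssim r^{-n-1-j}$. Let $A=n+2\beta+4$. The $x$-derivatives of $H_r$ of order at most $\beta+2$ are $\lesssim r^{-A}$. When $E=E_1$, the same bound holds for their $\cC^{1+\sigma}$ norms in $t$, by (i). Since $D\psi\in\cC^\beta_E$, we get $\|S_2\|_{\cC_E^{1+\sigma}}\lesssim r^{-A}$ near $0$. Therefore
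$$
|\Delta_h^NS[\chi v]|\lesssim|h|^\sigma r^{\theta-2s}+|h|^{1+\sigma}r^{-A}.
$$
For $r=|h|^{1/(2A)}$, the right-hand side is $\lesssim|h|^{\sigma+2\ep_\beta}$. As $\sigma+2\ep_\beta>\beta+\ep_\beta$, the claim follows from \eqref{eq:D2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BHP}]
The lower bound on $u$ and \eqref{eq:trace} give $\cN[u]\ge c'>0$ near $0$. Hence the trace exists, and $q=\cN[v]/\cN[u]$.

Take $E=E_0$ in case (i) and $E=E_1$ in case (ii). With $H$ as in \eqref{eq:tail},
\begin{equation}\label{eq:split}
\cN[v]=(F+H)\circ\Psi(\cdot,0)+S[\chi v].
\end{equation}
Both terms belong to $\cC_E^{\beta+\ep}$ near $0$, by \eqref{eq:tailreg} and Lemma~\ref{lem:gain}(ii). The same holds for $u$, and the theorem follows.
\end{proof}

\section{Higher regularity of the free boundary}\label{sec:HO}

We return to the solution $w$ of \eqref{eq:pde}. Given a regular point, we rotate coordinates and translate the corresponding free boundary point to the origin of space-time. Then \eqref{eq:g} holds by Theorem~\ref{thm:C11}.

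By Lemma~\ref{lem:basic}, every first-order derivative $\partial w$ is a solution in the sense of Theorem~\ref{thm:BHP}, with $\cN[\partial w]=(\partial m)\circ\Psi(\cdot,0)$. In particular, $\cN[\partial_tw]>0$, so $u=\partial_tw$ satisfies the lower bound in that theorem. By \eqref{eq:grad},
\begin{equation}\label{eq:boot}
(\partial_i\Gamma)\circ\psi=-\frac{\cN[\partial_iw]}{\cN[\partial_tw]},\qquad D_yg=\Bigl(\frac{(-\nabla_{x'}\Gamma,\,1)}{\partial_n\Gamma}\Bigr)\circ\psi.
\end{equation}

\subsection{The regularity in space}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}(i)]
By Theorem~\ref{thm:C11}, $D_yg\in\cC^1_{E_0}$ near $0$. If $D_yg\in\cC_{E_0}^\beta$ near $0$, then Theorem~\ref{thm:BHP}(i) and \eqref{eq:boot} give $D_yg\in\cC_{E_0}^{\beta+\ep_\beta}$ in a smaller neighborhood. Since $\ep_\beta$ is bounded below on bounded sets of $\beta$, every exponent is reached in finitely many steps. The argument applies at each point of the graph of $g$, which proves the assertion.
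\end{proof}

\subsection{The regularity in time}
If $\partial_tw$ is weakly $\cC^\beta$ at $t_0$, then $w$ and $\nabla w$ are weakly $\cC^{\beta+1}$ at $t_0$. The same iteration, now with Theorem~\ref{thm:BHP}(ii), therefore gives the following result.

\begin{lemma}\label{lem:time}
Let $\beta\ge1$. If $\partial_tw$ is weakly $\cC^\beta$ at $t_0$, then $g$ and $\Gamma$ are $\cC^{\beta+1}$ near every regular point of $\{\Gamma=t_0\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}(ii)]
The function $v=\partial_tw$ is Lipschitz, hence weakly $\cC^1$ at $t_0$. We claim that if $v$ is weakly $\cC^\beta$ at $t_0$ with $\beta\ge1$, then it is weakly $\cC^{\beta+1/2}$ at $t_0$.

The slice $\{\Gamma=t_0\}$ is compact. By Lemma~\ref{lem:time}, we may apply Lemma~\ref{lem:gain}(i) with $\sigma=\beta-1/2$ at each of its points. We obtain finitely many $\chi_i\in C_c^\infty$, with $\sum\chi_i=1$ near the slice, such that each $\chi_iv$ is weakly $\cC^{\beta+1/2}$.

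Write $1-\sum\chi_i=\chi_-+\chi_+$, where $\chi_\pm$ are smooth with bounded derivatives and are supported in $\{\pm(\Gamma-t_0)\ge\delta\}$ for some $\delta>0$. For $t$ near $t_0$, we have $\chi_+v=0$. Since $Pv=0$ on $\supp\chi_-$ for such $t$,
$$
\frac d{dt}\int\chi_-v\phi\,dx=-\int v\,L^*(\chi_-\phi)\,dx.
$$
Thus $\chi_-v$ is weakly $\cC^{\beta+1}$, and the claim follows.

By induction and Lemma~\ref{lem:time}, $\Gamma$ is $C^k$ near the slice for every $k$. By compactness, all nearby slices are regular as well, so the same holds for them. This proves the theorem.
\end{proof}

The next lemma identifies the leading singularity in time. For a test function $\phi$, put
$$
I_\phi(t):=-\int\partial_tw\,L^*\phi\,dx-\int_{\{\Gamma>t\}}\partial_tm\,\phi\,dx.
$$
Since $\partial_t^2w=\mathbf 1_\Omega\,\partial_tm$ a.e.\ and $\partial_tm=-L\partial_tw$, we have $I_\phi(t)=\int\partial_t^2w\,\phi\,dx$ for a.e.\ $t$.

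\begin{lemma}\label{lem:vol}
Suppose that \eqref{eq:vol} holds for some $\tau\in[0,1)$, and let $\tau'<\min\{1,\tau+1-2s\}$. Then, for $t<t'$ close to $t_0$,
$$
\Bigl|I_\phi(t')-I_\phi(t)-\int_{\{t<\Gamma\le t'\}}\partial_tm(t,x)\phi(x)\,dx\Bigr|\lesssim\|\phi\|_{(1)}(t'-t)^{\tau'}.
$$
\end{lemma}

\begin{proof}
Let $h=t'-t$. The first term in $I_\phi$ is Lipschitz in $t$. It remains to estimate the integral of $(\partial_tm(t',x)-\partial_tm(t,x))\phi(x)$ over $\{\Gamma>t'\}$.

For $x$ in this set, put $d=\min\{\Gamma(x)-t',1\}$. Then
$$
\partial_tm(t',x)-\partial_tm(t,x)=\int\bigl(\partial_tw(t',x+\xi)-\partial_tw(t,x+\xi)\bigr)K(\xi)\,d\xi.
$$
The difference under the integral vanishes for $|\xi|<cd$ and is $\lesssim\min\{h,|\xi|\}$. So the integral is $\lesssim h(h+d)^{-2s}$.

By \eqref{eq:vol}, the set $\{0<d\le2^jh\}$ has measure $\lesssim(2^jh)^\tau$ as long as $2^jh\le\delta/2$. Summing over dyadic ranges of $d$, we bound the total by a multiple of
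$$
\|\phi\|_{(0)}\Bigl(h+h\sum_{j\ge0,\ 2^jh\le\delta/2}(2^jh)^{\tau-2s}\Bigr)\lesssim\|\phi\|_{(0)}\,h^{\tau'}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Write $\tau_0=\tau(t_0)$.

\step1 If $0<\tau<\tau_0$, then Lemma~\ref{lem:vol} and \eqref{eq:vol} show that $\partial_tw$ is weakly $\cC^{1+\tau}$ at $t_0$. By Lemma~\ref{lem:time}, $\Gamma$ is $C^{2,\tau}$ near $x_0$.

\step2 For the remaining assertions, we may assume $\tau_0<1$. Take $\tau=0$ if $\tau_0=0$, and otherwise take $\tau<\tau_0$ close to $\tau_0$. We can then fix $\tau'$ with
$$
\tau_0<\tau'<\min\{1,\ \tau+1-2s,\ \tau+\ep_{1+\tau}\}.
$$
By Step 1, or by Theorem~\ref{thm:C11} if $\tau=0$, the hypotheses of Lemma~\ref{lem:gain} hold with $E=E_1$ and $\beta=1+\tau$, for both $\partial_tw$ and $\partial_nw$.

Translate $(t_0,x_0)$ to the origin, and fix a cutoff $\chi$ with small support, equal to $1$ near $0$. Lemma~\ref{lem:gain}(ii) gives $S[\chi\partial_tw]\in\cC^{1+\tau'}$ near $0$. Since $\partial_nw$ is weakly $\cC^2$, we also have $\cN[\partial_nw]\in\cC^{1+\tau'}$ near $0$, by \eqref{eq:split} and \eqref{eq:tailreg}.

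Consider the far-field contribution
$$
Y(t):=\int\partial_tw(t,x)\phi^t(x)\,dx,\qquad\phi^t(x):=(1-\chi(x))K(x-\psi(0,t)).
$$
By \eqref{eq:boot} and \eqref{eq:split},
\begin{equation}\label{eq:Y}
Y(t)=-\bigl(\partial_{y_n}g\;\cN[\partial_nw]+S[\chi\partial_tw]\bigr)(0,t).
\end{equation}
For a.e.\ $t$, we have
$$
Y'(t)=I_{\phi^t}(t)+\int\partial_tw\,\partial_t\phi^t\,dx.
$$
The last integral is Lipschitz in $t$, and $\|\phi^{t'}-\phi^t\|_{(1)}\lesssim|t'-t|$. Hence Lemma~\ref{lem:vol} gives, for a.e.\ $t<t'$ near $0$,
$$
\int_{\{t<\Gamma\le t'\}}\partial_tm(t,x)\,\phi^t(x)\,dx\le|Y'(t')-Y'(t)|+C(t'-t)^{\tau'}.
$$
The domain of integration lies in a fixed bounded set. By Lemma~\ref{lem:basic}(iii) and \eqref{eq:K}, the integrand is nonnegative, and it is bounded below by a positive constant outside $\supp\chi$. On $\supp\chi$ we have $\partial_n\Gamma\gtrsim1$, so that part of the domain has measure $\lesssim t'-t$. We conclude that
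\begin{equation}\label{eq:final}
|\{t<\Gamma\le t'\}|\lesssim|Y'(t')-Y'(t)|+(t'-t)^{\tau'}.
\end{equation}

\step3 Suppose that $\Gamma$, and hence $g$, is $C^{2,\tau_1}$ near the point for some $\tau_1>\tau_0$. By \eqref{eq:Y}, $Y'$ is H\"older continuous with exponent $\min\{\tau_1,\tau'\}>\tau_0$. Then \eqref{eq:final} gives \eqref{eq:vol} with this exponent, for almost all pairs $t<t'$ and hence, by monotonicity, for all. This contradicts the definition of $\tau_0$.

Finally, suppose that the slice has positive measure, so that $\tau_0=0$. If $\Gamma$ were $C^2$ near the point, then $Y'$ would be continuous by \eqref{eq:Y}. Letting $t\uparrow0$ and $t'\downarrow0$ in \eqref{eq:final}, we would find that the slice has measure zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) By \eqref{eq:init}, $\Gamma=0$ where $f>0$ and $\Gamma>0$ where $f<0$. If $\inf f<0$, then continuity shows that $\Gamma$ is nonconstant on some segment in $G$. So regular points exist.

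Let $x_0$ be regular and $t_0=\Gamma(x_0)$. The open set $\{\Gamma>t_0\}$ is nonempty, and $m(t_0,\cdot)$ is smooth there, because $w(t_0,\cdot)$ vanishes on it. Take $\eta\in C_c^\infty(\{\Gamma>t_0\})$ with $0\le\eta\le1$ and $\eta=1$ in a ball $B$. Set
$$
\tilde f=f-\eta\,m(t_0,\cdot).
$$
This function satisfies \eqref{eq:f}. On $\supp\eta$ and for $t\le t_0$, the function $m$ is nonpositive and nondecreasing in $t$. Therefore
$$
\tilde f-Lw=m(t,\cdot)-\eta\,m(t_0,\cdot)\le(1-\eta)\,m(t_0,\cdot)\le0.
$$
By uniqueness, the solution $\tilde w$ for $\tilde f$ coincides with $w$ for $t\le t_0$. In particular, $\tilde m(t_0,\cdot)=(1-\eta)m(t_0,\cdot)$.

By Lemma~\ref{lem:basic}(iii), $\tilde\Gamma=t_0$ in $B$, and $x_0$ is a regular point with $\tilde\Gamma(x_0)=t_0$. Theorem~\ref{thm:exact} now shows that $\tilde\Gamma$ is not $C^2$ near $x_0$.

(ii), (iii) Let $\Sigma$ be the set of singular points in $\{\Gamma=t_0\}$, and suppose that it is nonempty. By Theorem~\ref{thm:C11}, its $r$-neighborhood lies in $\{|\Gamma-t_0|\le Cr^2\}$ for small $r$. Hence its upper Minkowski dimension is at most $n-2\tau(t_0)$.

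In case (ii), $\tau(t_0)=1$ by Theorem~\ref{thm:exact}, and the assertion follows. For $n=1$, we obtain $\tau(t_0)\le1/2$ whenever $\Sigma\ne\emptyset$. So (iii) follows from Theorems~\ref{thm:smooth}(ii) and~\ref{thm:exact}.
\end{proof}

\begin{remark}
If $f=-L\varphi$, then the function $\tilde f$ above corresponds to the obstacle $\varphi-\int_0^\infty e^{-tL}(\tilde f-f)\,dt$. The integral converges because $n>2s$. This obstacle is smooth and has bounded derivatives of all orders, but it need not have compact support.
\end{remark}

\end{document}
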